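# The Graham–Häggkvist conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graham and Häggkvist conjectured that every $2m$-regular graph on $n$ vertices decomposes into $n$ copies of any tree with $m$ edges. We prove that it always contains $(1-O(m^{-c}))n$ edge-disjoint copies, where $c>0$ is an absolute constant. No assumption is made on the tree or on the host graph. We also prove asymptotic forms of the bipartite Graham–Häggkvist conjecture and of the Kouider–Lonc conjecture.

## 1. Introduction

All graphs are finite and simple.

**Conjecture (Graham and Häggkvist [6]).** Let $T$ be a tree with $m$ edges. Every $2m$-regular graph, and every $m$-regular bipartite graph, decomposes into edge-disjoint copies of $T$.

Kouider and Lonc [10] conjectured a stronger form for paths in $2m$-regular graphs, in which every vertex is an end of exactly two paths. Previous results restrict either the host graph or the tree (see also the survey [5]).

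* **Large girth or special structure.** Häggkvist [6] treated hosts whose girth is at least the diameter of $T$. Kouider and Lonc [10] treated paths when the girth is at least $(m+3)/2$. Botler and Talon [2] removed the girth condition for paths of length 4. Other special trees and hosts appear in [7, 8].
* **Dense hosts.** The case $K_{2m+1}$ is Ringel's conjecture. Montgomery, Pokrovskiy and Sudakov proved it asymptotically [12] and then for all large $m$ [13]. Keevash and Staden [9] independently proved it for large dense quasirandom hosts. Condon, Kim, Kühn and Osthus [3] obtained approximate decompositions into bounded-degree trees when the degree of the host exceeds $(1/2+o(1))n$.
* **Arbitrary hosts.** Montgomery, Müyesser, Pokrovskiy and Sudakov [11] proved that all but an $o(1)$ fraction of the edges of any $d$-regular graph can be decomposed into *paths* of length $(1-o(1))d$.

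We prove the conjecture asymptotically for all trees and all hosts.

**Theorem 1.** There is an absolute constant $c>0$ such that the following holds for all sufficiently large $d$. Put $\delta=d^{-c}$. Let $G$ be a $d$-regular graph and $T$ a tree with $m\ge1$ edges.

* **(a)** If $m\le d/2$, then $G$ contains at least $(1-2\delta)|V(G)|$ edge-disjoint copies of $T$.
* **(b)** If $G$ is bipartite and $m\le(1-\delta)d$, then $G$ contains at least $(1-2\delta)|V(G)|/2$ edge-disjoint copies of $T$.
* **(c)** If $m\le(1-\delta)d$ and $\Delta(T)\le d^{0.99}$, then all but at most $3\delta e(G)$ edges of $G$ can be decomposed into copies of $T$.

In (a) and (b), given any set $Z_0$ of at most $d^c$ vertices of $T$, we can also require each $z\in Z_0$ to have different images in different copies.

Part (a) with $d=2m$ and part (b) are the asymptotic forms of the two halves of the conjecture. Taking $Z_0$ to be the two ends of a path gives the Kouider–Lonc conjecture asymptotically. Part (c) extends the theorem of [11] from paths to trees, with polynomial error terms. It needs some degree condition, since stars with almost $d$ edges miss about a quarter of the edges of $K_{d+1}$. We do not prove the exact conjectures.

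**Method.** We remove random copies of $T$ one at a time, as in the semi-random method [14]. This requires a random embedding that uses all remaining edges about equally often. A random walk indexed by $T$ does so, but it is not injective. Forcing injectivity perturbs each step, and $T$ can be deep enough for the perturbations to accumulate.

We force injectivity with martingale weights, adapted from work of Blikstad, Svensson, Vintan and Wajc [1] on online edge colouring. The resulting perturbation creates very little entropy. The main new tool, Lemma 3, says that given a few cost functions, we can trim a graph so that no such perturbation noticeably increases their expectations. The minimax theorem then gives nearly uniform edge probabilities. As in [9], each high-degree vertex of $T$ is mapped at most once to each host vertex, and its edges are reserved separately.

## 2. Conventions

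Fix constants $1\ll C_1\ll C_2\ll C_3\ll1/c$, let $d$ be large, and put
$$\delta=d^{-c},\quad \varepsilon=\delta^3,\quad \gamma=\varepsilon^2,\quad h=\delta^{-C_1},\quad \zeta=\delta^{C_2},\quad K=\zeta^{-6},\quad \eta=\delta^{C_3}.$$
Constants implicit in $O(\cdot)$ do not depend on $c$ or the $C_i$. Thus
$$\log d\ll\delta^{-1},\quad \delta^{-O(1)}\ll h,\quad h^{O(1)}\ll\zeta^{-1},\quad K^{O(1)}\ll\eta^{-1},\quad \eta^{-O(1)}\ll d^{0.001}.$$
We write $x\lesssim y$ for $x\le(1+O(\gamma))y$, and $x\sim y$ for $x=(1\pm O(\gamma))y$. We omit immaterial rounding. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $d^{-\omega(1)}$, uniformly in $G$ and $T$.

We use Freedman's inequality [4] in the following form. A martingale whose increments have size at most $b$, and whose conditional variances sum to at most $V$, stays w.o.p. within $(\sqrt V+b)\log^2d$ of its initial value. In particular, a sum of variables in $[0,b]$ whose conditional means total at most $\mu$ is w.o.p. at most $\mu+(\sqrt{b\mu}+b)\log^2d$.

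**Theorem 2.** Let $G$ be $d$-regular, let $T$ be a tree with $m$ edges, and let $Z_0\subseteq V(T)$ have at most $h$ elements. Suppose one of the following holds.

* **(A)** $m\le d/2$, $n=|V(G)|$ and $\lambda=1-\delta$.
* **(B)** $G$ is bipartite, $m\le(1-\delta)d$, $n=|V(G)|/2$ and $\lambda=1-\delta$.
* **(C)** $d/2\le m\le(1-\delta)d$, $\Delta(T)\le d/h^2$, $n=|V(G)|$ and $\lambda=(1-\delta)d/(2m)$.

Then there are at least $(1-3\varepsilon)\lambda n$ edge-disjoint embeddings of $T$ in $G$, no two of which agree at a vertex of $Z_0$.

Parts (a) and (b) of Theorem 1 follow at once. For (c), if $m<(1-\delta)d/2$, chain copies of $T$ together by identifying leaves, to obtain a tree with between $(1-\delta)d/2$ and $(1-\delta)d$ edges. Then apply (A) or (C). The rest of the paper proves Theorem 2.

## 3. Perturbed random walks

For a bipartite graph $H$, put $\nu_H(x)=\deg_H(x)/e(H)$. This is a probability measure on each side. A *cost function* on a finite set is a nonnegative function with mean 1. Given $H'\subseteq H$, call a vertex $x$ of $H'$ *damaged* if $\deg_{H'}(x)<(1-\sqrt\eta)\deg_H(x)$.

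**Lemma 3.** Let $H$ be bipartite with maximum degree at most $d$. Let $g_1,\dots,g_r$ be cost functions on $E(H)$, where $r\le1/\eta$, and let $E_0$ be a set of at most $\eta^2e(H)$ edges. There is a subgraph $H'\subseteq H-E_0$ without isolated vertices with the following properties.

**(i)** We have $e(H')\ge(1-3\eta)e(H)$, $\deg_{H'}\ge\frac13\deg_H$ on $V(H')$, and $g_i\le\eta^{-3}$ on $E(H')$.

**(ii)** Let $P$ be the simple random walk kernel of $H'$. Let $0\le\ell\le d$, and let $Q_1,\dots,Q_\ell$ be transition kernels supported on $E(H')$ such that
$$\|Q_j(v,\cdot)-P(v,\cdot)\|_2\le d^{-0.99}\quad\text{for all }j,v.$$
Let $x_{-1}x_0$ be a uniformly random edge of $H'$, with $x_0$ on a prescribed side, and draw $x_j$ from $Q_j(x_{j-1},\cdot)$. Then
$$\mathbb E\,g_i(x_{\ell-1}x_\ell)\le1+4\eta\ \text{ for all }i,\qquad \mathbb P(x_\ell\text{ is damaged})\le3\sqrt\eta .$$

*Proof.* **Choice of $H'$.** Let $E_1$ consist of $E_0$ and the edges where some $g_i$ exceeds $\eta^{-3}$. Then $|E_1|\le2\eta^2e(H)$. Write $g=(g_1,\dots,g_r)$. Over all subgraphs $H'\subseteq H-E_1$, and all maps $a:E(H')\to\mathbb R^r$ that are constant on each component, maximise
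$$\Phi=\sum_{e\in E(H')}\bigl(1-\eta^9\|g(e)-a(e)\|_2^2\bigr)-\frac{1-\eta}2\sum_{x\in V(H')}\deg_H(x).$$
For a given $H'$, the best $a$ is the mean of $g$ on each component. So a maximum exists, and with this $a$ each term of the first sum lies in $[1-\eta^2,1]$. We may assume that the maximiser has no isolated vertices.

The choice $H-E_1$ gives $\Phi\ge(\eta-3\eta^2)e(H)$, while always $\Phi\le\eta e(H')$. Hence $e(H')\ge(1-3\eta)e(H)$.

For $W\subseteq V(H')$, let $\partial W$ be the number of edges of $H'$ leaving $W$. Deleting $W$ does not increase $\Phi$, so
$$\sum_{x\in W}\bigl((1-\eta)\deg_H(x)-\deg_{H'}(x)\bigr)\le\partial W. \tag{1}$$
Taking $|W|=1$ completes the proof of (i).

We could instead delete the edges leaving $W$ and add $\eta$ to $a_i$ on the edges inside $W$. This does not increase $\Phi$ either, so
$$\sum_{e\in E(H'[W])}\bigl(g_i(e)-a_i(e)-\eta/2\bigr)\le\eta^{-10}\,\partial W. \tag{2}$$

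**The law of the walk varies slowly along edges.** Let $\mu_j$ be the law of $x_j$, and $F_j$ the law of the edge $x_{j-1}x_j$. Let $\hat\mu_j$ be the law of a uniformly random edge of $H'$ at $x_j$. For $j\le0$, extend these definitions using the stationary walk, with $Q_j=P$. Put
$$b_j=\|\hat\mu_j-\hat\mu_{j-1}\|_1,\qquad b'_j=\|\mu_j-\mu_{j-2}\|_1=\|\hat\mu_j-\hat\mu_{j-2}\|_1 .$$
We claim that $b_\ell=O(d^{-0.04})$.

The $\chi^2$-divergence of $Q_j(v,\cdot)$ from $P(v,\cdot)$ is at most $d^{-0.98}$. So their relative entropy is at most $d^{-0.98}$, and their $\ell^1$-distance is at most $d^{-0.49}$. Write $D$ for relative entropy. Expanding the relative entropy of $F_j$ with respect to a uniform edge by the chain rule, from each of its two ends, gives
$$D(\mu_{j-1}\|\nu_{H'})+D(F_j\|\hat\mu_{j-1})=D(\mu_j\|\nu_{H'})+D(F_j\|\hat\mu_j).$$
Here $D(F_j\|\hat\mu_{j-1})\le d^{-0.98}$ and $\mu_0=\nu_{H'}$. Summing over $j$ yields $\sum_jD(F_j\|\hat\mu_j)\le d^{0.02}$. Pinsker's inequality gives $b_j\le d^{-0.49}+\sqrt{2D(F_j\|\hat\mu_j)}$. Therefore $\sum_jb_j^2\le6d^{0.02}$, and
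$$\text{any $k$ consecutive indices include a $j$ with } b_j\le3d^{0.01}k^{-1/2}. \tag{3}$$

Transition kernels and taking marginals both contract the $\ell^1$-norm. With the triangle inequality, this gives
$$b'_j\le b_{j-1}+d^{-0.49},\qquad b'_{j+1}\le b'_j+2d^{-0.49},\qquad b_j\le b_{j-1}+b'_j.$$
The first two inequalities, with (3) for $k=d^{0.32}$, give $b'_j=O(d^{-0.15})$ for all $j\le\ell$. The third, with (3) for $k=d^{0.1}$, now gives $b_\ell=O(d^{-0.04})$.

**Proof of (ii).** Define $f$ on $V(H')$ as $\mu_{\ell-1}/\nu_{H'}$ on the side of $x_{\ell-1}$, and as $\mu_\ell/\nu_{H'}$ on the other side. Then
$$\int_0^\infty\partial\{f>u\}\,du=\sum_{xy\in E(H')}|f(x)-f(y)|=b_\ell\,e(H').$$
Integrating (2) over these level sets gives
$$\sum_{xy\in E(H')}\frac{\min(f(x),f(y))}{e(H')}\bigl(g_i(xy)-a_i(xy)-\eta/2\bigr)\le\eta^{-10}b_\ell .$$
The measure $\min(f(x),f(y))/e(H')$ is within $b_\ell+d^{-0.49}$ of $F_\ell$ in $\ell^1$. Hence the $F_\ell$-mean of $g_i-a_i$ is at most $3\eta/4$. The walk never changes component, so the $F_\ell$-mean of $a_i$ equals the mean of $g_i$ over $E(H')$. That mean is at most $1/(1-3\eta)$, which proves the first bound.

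Integrating (1) in the same way gives
$$\sum_{j\in\{\ell-1,\ell\}}\mathbb E\left[(1-\eta)\frac{\deg_H(x_j)}{\deg_{H'}(x_j)}-1\right]\le b_\ell .$$
Both degree ratios are at least 1, so each has expectation at most $1+3\eta$. Markov's inequality gives the second bound. ∎

## 4. Avoiding used vertices

Root $T$ and let $\Gamma$ be a $d$-regular graph. A *run* places the vertices of $T$ in a fixed order, each non-root vertex at a neighbour of the image of its parent. It may stop early. We write $\varphi$ for the resulting partial map.

Certain vertices, called *hubs* and including the root, may be placed by any rule. Every other vertex $t$ has a *proposal* $P_t(v,\cdot)$ for each possible image $v$ of its parent. This is a probability distribution on $N(v)$ with entries at most $K/d$. The proposals may themselves be random, but they are drawn before the run starts.

Start with weights $M(x)=1$ for all $x$. To place a non-hub $t$ whose parent is at $v$, put
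$$\Sigma=\sum_xP_t(v,x)M(x).$$
Let the *load* $L(x)$ be the total probability assigned to $x$ by the proposals used so far, including the current one. The run becomes *spoiled* if $|\Sigma-1|>\gamma$ or if some load exceeds $1-\varepsilon/2$.

* If the run is not spoiled, draw $\varphi(t)$ from $q(x)=P_t(v,x)M(x)/\Sigma$. Set $M(\varphi(t))=0$, and divide every other $M(x)$ by $1-q(x)$.
* Once the run is spoiled, draw from $q=P_t(v,\cdot)$ and leave $M$ unchanged.

An unspoiled run maps the non-hubs injectively. For an unused vertex $x$, each update lowers $1/M(x)$ by $P_t(v,x)/\Sigma$. Hence we always have
$$M(x)\le3/\varepsilon,\qquad q(x)\le4P_t(v,x)/\varepsilon. \tag{4}$$

**Localisation.** The order of $\Gamma$ is not bounded in terms of $d$, so union bounds need the following observation. Suppose each vertex $v$ has $d^{O(1)}$ associated martingales, which are constant until the run first uses a vertex within distance 2 of $v$. This happens for at most $2d^3$ vertices in any run. Applying Freedman's inequality conditionally from these stopping times shows that its conclusion holds w.o.p. for all $v$ simultaneously.

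**Lemma 4.** Let $t$ be a non-hub.

**(i)** For each $v$, fix at most $d^3$ vectors $g\in\mathbb R^{N(v)}$ with $\|g\|_2\le1$. Then w.o.p., if $t$ is placed with its parent at $v$, we have $|\Sigma-1|\le\gamma$ and
$$|\langle g,q-P_t(v,\cdot)\rangle|\le d^{-0.995}$$
for all the vectors $g$ belonging to $v$.

**(ii)** Suppose $P_t$ is not random. Let $Q_t(v,\cdot)$ be the law of $\varphi(t)$ given that $t$ is placed with its parent at $v$. Then w.o.p., if $t$ is placed, the image $v$ of its parent satisfies $\|Q_t(v,\cdot)-P_t(v,\cdot)\|_2\le d^{-0.99}$.

*Proof.* For (i), condition on the proposals. For a fixed $g$ with $\|g\|_2\le1$, the process $\langle g,M-1\rangle$ is a martingale. Indeed, when an update chooses $y$, its increment is $\langle g',q\rangle-g'(y)$, where $g'=gM/(1-q)$.

By (4), the increments are $O(1/\varepsilon)$ and each conditional variance is $O(K/(\varepsilon^3d))$. There are at most $d$ steps, so w.o.p. $|\langle g,M-1\rangle|\le K^2$ throughout.

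Write $P=P_t(v,\cdot)$. We have $\|P\|_2\le\sqrt{K/d}$, and the pointwise product $gP$ has $\|gP\|_2\le K/d$. Apply the preceding bound, with localisation, to the normalisations of $P$ and $gP$. We get $|\Sigma-1|\le K^{5/2}/\sqrt d$ and
$$|\langle g,q-P\rangle|\le\frac{|\langle gP,M-1\rangle|+|\Sigma-1|\,|\langle g,P\rangle|}{\Sigma}\le\frac{3K^3}d .$$

For (ii), apply (i) to the unit vector in the direction of $Q_t(v,\cdot)-P_t(v,\cdot)$. This difference is the conditional mean of $q-P$ given $v$. If its norm exceeds $d^{-0.99}$, then the conclusion of (i) fails with conditional probability at least $1/d$. So such vertices $v$ have total probability $d^{-\omega(1)}$. ∎

## 5. Reserving edges and vertices

### The tree

Let $\sigma(t)\in\{0,1\}$ be the parity of the depth of $t$. The *hubs* are the root, the members of $Z_0$, and the vertices with more than $d/h$ children or more than $d/h$ grandchildren. There are at most $4h$ hubs.

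A *satellite* of a hub $z$ is a child of $z$ whose subtree contains no hub. Vertices that are neither hubs nor satellites are *ordinary*. The edges of $T$ fall into the following classes.

* A *star edge* joins a hub to one of its satellites.
* A *link* is any other edge meeting a hub. There are at most $8h$ links.
* An edge of *kind* $\kappa\in\{0,1\}$ joins a satellite to a child of parity $\kappa$.
* An edge of *kind* 2 joins two ordinary vertices.

Let $m_\kappa$ be the number of edges of kind $\kappa$. Let $k_z$ be the number of satellites of $z$, and let $k'_z$ be their total number of children. Put
$$\rho_\kappa=\frac{(1+\delta)\lambda m_\kappa}d+\varepsilon,\qquad \beta_z=\frac{(1+\varepsilon)k_z}d+\frac\varepsilon h,\qquad \alpha_\sigma=\frac{\#\{\text{ordinary }t:\sigma(t)=\sigma\}}d+\varepsilon .$$

### The host

In case (B), let $\Gamma=G$. Otherwise let $\Gamma$ be the bipartite double cover of $G$. In each case $\Gamma$ is $d$-regular, has sides $V^0,V^1$ of size $n$, and projects onto $G$. We will map each $t$ into $V^{\sigma(t)}$.

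Give each vertex of $G$ a random colour from $[K]$, and put each edge in a graph $R$ with probability $\gamma$, all independently. Put $d'=(1-\gamma)d$. By Chernoff's bound and the local lemma, we can fix an outcome in which every vertex has, in each colour, $(1\pm\zeta^2)\gamma d/K$ neighbours in $R$ and $(1\pm\zeta^2)d'/K$ neighbours in $G-R$. Lift the colours and $R$ to $\Gamma$. By double counting, each colour occurs $(1\pm O(\zeta^2))n/K$ times on each side.

Call the colours in $S=[\lambda K]$ *types*. All hubs of a copy of type $s$ will have colour $s$. Put $w(b)=1+\delta$ for $b\notin S$, and $w(b)=1-\delta(1-\lambda)/\lambda$ for $b\in S$. Then $w$ has mean 1, and $1-\delta\le w\le1-\delta^2$ on $S$.

The *pair* of an edge of $\Gamma-R$ is $(a,b)$, where $a$ and $b$ are the colours of its ends in $V^0$ and $V^1$. Independently for each unordered pair $\{a,b\}$ of distinct colours, perform the following two-step experiment.

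**Step 1.** Give each of $(a,b)$ and $(b,a)$ at most one *role*. An ordered pair $(a,b)$ receives

* role $\kappa\in\{0,1,2\}$ with probability $\rho_\kappa$;
* role $z$, for a hub of parity 0, with probability $w(b)\beta_z\mathbf 1_{a\in S}$;
* role $z$, for a hub of parity 1, with probability $w(a)\beta_z\mathbf 1_{b\in S}$.

In cases (A) and (C), we require that at most one of the two ordered pairs receives a role.

To see that this is possible, put $m'=m_0+m_1+m_2$ and $m''=\sum_zk_z$. In case (B), the probabilities for one ordered pair total at most $(1+\delta)m/d+O(\varepsilon)$. In the other cases, those for both ordered pairs total at most
$$2(1+\delta)\lambda m'/d+2(1-\delta^2)m''/d+O(\varepsilon).$$
Each total is at most $1-\delta^2+O(\varepsilon)<1$. In case (C) this uses $m''\le4d/h$.

Let $G_\kappa$ consist of the edges of $\Gamma-R$ whose pair has role $\kappa$. For a type $s$ and a hub $z$, let $B_{s,z}\subseteq V^{1-\sigma(z)}$ consist of the vertices whose colour $b$ is such that $(s,b)$ has role $z$ (if $\sigma(z)=0$) or $(b,s)$ has role $z$ (if $\sigma(z)=1$).

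**Step 2.** For each type $s\in\{a,b\}$ and each $\sigma$, with probability $\alpha_\sigma$ put all vertices of $V^\sigma$ of the other colour into a set $A_s^\sigma$. For fixed $s$, make these two events disjoint from each other and from the events that put this colour into some $B_{s,z}$. This is possible because
$$\alpha_0+\alpha_1+(1+\delta)\sum_z\beta_z\le1-\delta^2+O(\varepsilon).$$

For each type $s$, the sets $A_s^0$, $A_s^1$ and $B_{s,z}$ now avoid colour $s$ and have pairwise disjoint projections to $G$. Also, distinct edges of $\Gamma-R$ with a role have distinct projections.

We fix an outcome in which the following counts hold, up to factors $1\pm\zeta^2$, for all choices of the indices. "Joined" refers to the ordered pair determined by the side containing the set in question.

1. $A_s^\sigma$ has $\alpha_\sigma K$ colours, and $B_{s,z}$ has $\beta_zK$ colours.
2. For $a\ne s$, a fraction $\rho_\kappa$ of the colours of each of these sets is joined to $a$ with role $\kappa$.
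3. For distinct $a,a'\ne s$, a fraction $\rho_2\rho_\kappa$ of the colours of $A_s^\sigma$ is joined to $a$ with role 2 and to $a'$ with role $\kappa$.
4. For $a\ne b$, a fraction $\alpha_0\alpha_1$ of the types $s$ have $a$ in $A_s^0$ and $b$ in $A_s^1$. A fraction $w(a)\beta_z\alpha_{\sigma(z)}$ have $a$ in $B_{s,z}$ and $b$ in $A_s^{\sigma(z)}$.

Apart from $O(1)$ terms, each count is a sum of independent indicators with mean at least $K/h^2$. There are $K^{O(1)}$ counts, so Chernoff's bound provides such an outcome.

### States

The *resources* are the edges of $G_0\cup G_1\cup G_2$ and the pairs $(z,v)$ in which $z$ is a hub and $v\in V^{\sigma(z)}$ has a colour in $S$. A *state* is a set of surviving resources. Write $H_\kappa\subseteq G_\kappa$ for its graphs, and $Y_{s,z}$ for the set of vertices $v$ of colour $s$ such that $(z,v)$ survives.

Let $\varepsilon\le p\le1$. A vertex $u\in V^{1-\sigma}$ is *good* if the following hold for all types $s$, hubs $z$ and kinds $\kappa$. Conditions (G1)–(G3) are required only when $u$ does not have colour $s$.

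**(G1)** $|N_{H_\kappa}(u)\cap A_s^\sigma|=(1\pm\gamma)p\rho_\kappa\alpha_\sigma d'$.

**(G2)** If $\kappa=\sigma(z)=1-\sigma$, then $|N_{H_\kappa}(u)\cap B_{s,z}|=(1\pm\gamma)p\rho_\kappa\beta_zd'$.

**(G3)** For every $u'\in V^{1-\sigma}$,
$$|N_{H_2}(u)\cap N_R(u')\cap A_s^\sigma|\le(1+\gamma)p\rho_2\gamma\alpha_\sigma d.$$
If the colour of $u'$ is neither $s$ nor the colour of $u$, then also
$$|N_{H_2}(u)\cap N_{H_\kappa}(u')\cap A_s^\sigma|\le(1+\gamma)p^2\rho_2\rho_\kappa\alpha_\sigma d'.$$

**(G4)** If $\sigma(z)=\sigma$, then $|N_R(u)\cap Y_{s,z}|=(1\pm\zeta)p\gamma d/K$ and $|N_\Gamma(u)\cap Y_{s,z}|=(1\pm\zeta)pd/K$.

**(G5)** $H_2$ has $(1\pm\zeta)p\gamma\rho_2\alpha_0\alpha_1dd'$ edges between $N_R(u)\cap A_s^\sigma$ and $A_s^{1-\sigma}$.

Other vertices are *bad*. The state is *$p$-regular* if at most $d^{-10}n$ vertices are bad. When all resources survive, counts 1–3 show that every vertex satisfies these conditions with $p=1$ and relative error $O(\zeta^2)$.

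## 6. A nearly uniform random embedding

**Proposition 5.** Fix a $p$-regular state and a type $s$. There is a run that maps each hub $z$ into $Y_{s,z}$, its satellites into $B_{s,z}$, and ordinary vertices into $A_s^0\cup A_s^1$. It maps links into $R$, star edges into $\Gamma-R$, and edges of kind $\kappa$ into $H_\kappa$. Moreover:

**(F1)** With probability at least $1-\gamma$, all of $T$ is placed and the projection of $\varphi$ to $G$ is injective.

**(F2)** $\mathbb P(\varphi(z)=v)\lesssim K/(pn)$ for every hub $z$ and vertex $v$.

**(F3)** The expected number of tree edges mapped to a given edge of $H_2[A_s^0,A_s^1]$ is $\lesssim m_2/(p\rho_2\alpha_0\alpha_1nd)$. For an edge of $H_\kappa[B_{s,z},A_s^\kappa]$, where $\kappa=\sigma(z)$, it is $\lesssim k'_z/(p\rho_\kappa\beta_z\alpha_\kappa nd)$.

**(F4)** Given the past, an ordinary vertex is mapped to any specified vertex with probability at most $\delta^{-O(1)}/d$.

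**(F5)** For any fixed set of at most $Kn$ edges, the probability that some link is mapped into it is at most $\gamma$.

We prove this in four steps, omitting the subscript $s$.

### 6.1. Reference measures and hubs

Put $H=H_2[A^0,A^1]$ and $\nu=\nu_H$. For a hub $z$ with $\kappa=\sigma(z)$, let $J_z$ be the edge set of $H_\kappa[B_z,A^\kappa]$. By (G1) and (G2),
$$e(H)\sim p\rho_2\alpha_0\alpha_1nd,\qquad |J_z|\sim p\rho_\kappa\beta_z\alpha_\kappa nd,\qquad \nu(x)\sim\frac1{\alpha_\sigma n}\ \text{ for good }x\in A^\sigma.$$
By (G4) and double counting, $|Y_z|\sim pn/K$.

Let $\nu_t$ be uniform on $Y_t$ if $t$ is a hub, and let it be $\nu$ restricted to $A^{\sigma(t)}$ if $t$ is ordinary. All values of these measures are at most $K^{O(1)}/n$. For every good $u\in V^{1-\sigma(t)}$,
$$\nu_t(N_R(u))=(1\pm O(\zeta))\gamma d/n. \tag{5}$$
Indeed, by (G4) or (G5), the left side is the same for all good $u$ up to a factor $1\pm O(\zeta)$. Its sum over all $u$ is $(1\pm\zeta^2)\gamma d$, and the bad vertices contribute negligibly.

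Consider a link from $t$ to its child $t'$. Suppose the law of $\varphi(t)$ is at most $\Lambda\nu_t$ pointwise, where $\Lambda\le2$. Given $\varphi(t)=u$, draw $x$ from $\nu_{t'}$ conditioned on a subset of $N_R(u)$ of measure at least $(1-O(\zeta))\gamma d/n$. Each edge $ux$ then has probability at most
$$(1+O(\zeta))\Lambda\,\nu_t(u)\nu_{t'}(x)\frac n{\gamma d}\le\frac{K^{O(1)}}{nd}. \tag{6}$$
Summing over $u\in N_R(x)$ and using (5), each good $x$ has probability at most
$$(1+O(\zeta))\Lambda\,\nu_{t'}(x). \tag{7}$$

The *piece* of a hub $z$ consists of the non-hubs whose nearest hub ancestor is $z$. List the hubs as $z_1,z_2,\dots$ in order of depth. The run places each hub and then its piece, with parents before children.

The root is drawn from $\nu_{z_1}$. Any other hub $z$ is drawn from $\nu_z$ conditioned on the $R$-neighbourhood of its parent's image. If the vertex drawn is bad, the run stops without placing it. The rules below also use only good vertices.

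### 6.2. Policies

Fix a hub $z$. Call a vertex of its piece *marked* if it is the parent of a hub. Suppose we are given

* a cost function $g$ on $E(H)$;
* a cost function $g^*$ on $J_z$;
* for each marked $t$, a nonnegative function $g_t$ on $A^{\sigma(t)}$ with $\nu$-mean 1.

Regard $g_t$ as a cost function on $E(H)$ by evaluating it at the appropriate end. Apply Lemma 3 to $g$ and the $g_t$, with $E_0$ the set of edges having a bad end. Let $H'$ be the resulting graph, and let $A'$ be its set of undamaged vertices.

Let $J'$ consist of the edges of $J_z$ that have an end in $A'$ and satisfy $g^*\le1/\eta$. Call $y\in B_z$ *usable* if it is good and at least a fraction $1-\gamma$ of its $J_z$-edges lie in $J'$.

For $v\in Y_z$ put $X_v=N_{\Gamma-R}(v)\cap B_z$, so that $|X_v|\sim\beta_zd$. Call $v$ *suitable* if at least a fraction $1-\gamma$ of $X_v$ is usable and $\nu(N_R(v)\setminus A')\le\zeta\gamma d/n$.

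If $v=\varphi(z)$ is unsuitable, the run stops. Otherwise it places the whole piece by the rule of Section 4, with these proposals.

| Vertex | Proposal |
|---|---|
| satellite | uniform on the usable vertices of $X_v$ |
| child of a satellite | uniform on the $J'$-neighbours of the parent's image |
| ordinary child of $z$ | $\nu$ conditioned on $N_R(v)\cap A'$ |
| ordinary child of an ordinary vertex | uniform on the $H'$-neighbours of the parent's image |

We call this rule a *policy*. It is determined by $(H',J')$, so there are finitely many policies. Proposal entries are $\lesssim h/(\varepsilon d)$ for satellites and at most $\delta^{-O(1)}/d$ for ordinary vertices. Together with (4), this gives (F4).

Few vertices are unsuitable. On each side, the complement of $A'$ has $\nu$-measure at most $3\sqrt\eta$. So $(A^0\cup A^1)\setminus A'$ has $O(\sqrt\eta\,n)$ vertices, and $|J_z\setminus J'|=O(\sqrt\eta\,nd)$. Hence at most $K^{O(1)}\sqrt\eta\,n$ vertices of $B_z$ are unusable. An unsuitable vertex has at least $d/K$ neighbours that are unusable or lie in $(A^0\cup A^1)\setminus A'$. Therefore
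$$\text{at most }K^{O(1)}\sqrt\eta\,n\text{ vertices are unsuitable.} \tag{8}$$

### 6.3. Choosing the policies at random

We choose an independent random policy for each hub in turn. We maintain that the law of $\varphi(z_j)$ is at most $\Lambda_j\nu_{z_j}$, where $\Lambda_j=(1+C\zeta)^j$ and $C$ is a large absolute constant. Since $j\le4h$, we have $\Lambda_j\le1+\gamma$, which gives (F2). Laws here may have total mass less than 1, because the run can stop.

Suppose the distributions of the earlier policies have been chosen, and the bound holds for $z=z_j$. Fix any policy for $z$, with the cost functions defining it. Write $\mu\preceq\mu'$ if $\mu$ is at most $\mu'$ plus a measure of mass $O(d^{-0.49})$. By Lemma 4(ii), replacing the actual transition along one tree edge by its proposal changes the law of that edge by $O(d^{-0.49})$ in $\ell^1$.

Let $t_0$ be an ordinary vertex of the piece whose parent is not ordinary. If its parent is $z$, then (7) gives
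$$\operatorname{law}\varphi(t_0)\preceq(1+O(\zeta))\Lambda_j\,\nu .$$
Otherwise its parent is a satellite. By (G4), the law of the satellite is $\preceq(1+O(\gamma))/(\beta_zn)$ on $B_z$. By (G1), the law of the edge to $t_0$ is then $\preceq(1+O(\gamma))/|J_z|$. By (G2), $\operatorname{law}\varphi(t_0)\preceq(1+O(\gamma))\nu$. Since $g^*\le1/\eta$ on $J'$, we also get
$$\mathbb E\,g^*(\varphi(e))\lesssim1\quad\text{for each edge $e$ of kind 0 or 1 in the piece.} \tag{9}$$
Here and below, a cost counts as zero if the piece is not placed.

In both cases $\varphi(t_0)\in A'$, and on $A'$ we have $\nu\le(1+2\sqrt\eta)\nu_{H'}$.

Now let $t_0,t_1,\dots,t_\ell$ be a downward path of ordinary vertices. The run does not stop within a piece. So the laws of the successive vertices and edges of this path are obtained by applying the kernels $Q_{t_1},\dots,Q_{t_\ell}$ of Lemma 4(ii). This follows from the definition of these kernels and needs no Markov property.

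Replace every row that violates the bound in Lemma 4(ii) by the corresponding row of the simple random walk on $H'$. This changes the laws by $d^{-\omega(1)}$, and Lemma 3(ii) now applies to the kernels. The costs are at most $\eta^{-3}$ on $H'$, so the error measures contribute negligibly. We obtain
$$\mathbb E\,g(\varphi(e))\lesssim1\quad\text{for each edge $e$ of kind 2 in the piece,} \tag{10}$$
$$\mathbb E\,g_t(\varphi(t))\le(1+O(\zeta))\Lambda_j\quad\text{for each marked }t, \tag{11}$$
$$\mathbb P(\varphi(t)\text{ is damaged})\le4\sqrt\eta\quad\text{for each ordinary $t$ in the piece.} \tag{12}$$
The sharper error in (11) holds because a marked vertex has no satellite ancestor, so its $t_0$ is a child of $z$.

Associate with each policy a vector $\mathbf u$. It records the expected number of edges of the piece mapped to each edge of $H$ and of $J_z$. It also records $\mathbb P(\varphi(t)=x)$ for each marked $t$ and each $x$. Let $\mathbf u^*$ have the corresponding coordinates
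$$(1+O(\gamma))\frac{\#\{\text{edges of kind 2 in the piece}\}}{e(H)},\qquad(1+O(\gamma))\frac{k'_z}{|J_z|},\qquad(1+O(\zeta))\Lambda_j\nu_t(x),$$
with the constants from (9)–(11).

Every nonnegative vector $\mathbf w$ is, on each block of coordinates, a multiple of a possible choice of $g$, $g^*$ or $g_t$. By (9)–(11), the policy built from these choices satisfies $\langle\mathbf w,\mathbf u\rangle\le\langle\mathbf w,\mathbf u^*\rangle$. By the minimax theorem, some probability distribution on policies satisfies $\mathbb E\,\mathbf u\le\mathbf u^*$ in every coordinate. Use this distribution for $z$.

The parent of $z_{j+1}$ is an earlier hub or a marked vertex of an earlier piece. So (7) continues the induction. Later choices do not affect the laws already obtained, and summing over the pieces gives (F3).

By (6) and Lemma 4(ii), the law of each link is $\preceq K^{O(1)}/(nd)$ on edges. This gives (F5).

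### 6.4. Proof of (F1)

By (6), (8) and (F2), the run stops with probability at most $K^{O(1)}\sqrt\eta$. Each hub takes any specified value with conditional probability at most $K^{O(1)}/d$. So the probability that two hubs have the same projection is at most $K^{O(1)}/d$.

The sets $A^0,A^1,B_z$ have disjoint projections and avoid the colour of the hubs. It therefore remains to bound the probability that the run is spoiled. By Lemma 4(i), we need only bound the loads.

A vertex of $B_z$ has load $\lesssim k_z/(\beta_zd)\le1/(1+\varepsilon)$, which is below the threshold.

Consider a good vertex $x\in A^\sigma$. Its load comes from the ordinary vertices $t$ of parity $\sigma$, each of which contributes at most $\delta^{-O(1)}/d$. Write $t'$ and $t''$ for the parent and grandparent of $t$. We first set aside three groups of vertices $t$.

1. *$t'$ is a hub.* There are at most $4h$ such $t$.
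2. *$t'$ or $t''$ is ordinary and has a damaged image.* By (12), with probability $1-O(\eta^{1/4})$ there are at most $\eta^{1/4}d$ such $t$.
3. *$t''$ is a non-hub whose image has the colour of $x$.* A non-hub has at most $d/h$ grandchildren. By (4), it receives any specified colour with conditional probability at most $h^2/K$. By Freedman's inequality, w.o.p. there are $O(dh^{-1}\log^2d)$ such $t$ for every colour.

Outside these failure events, the three groups contribute at most $\gamma$ to every load.

For any remaining $t$, let $\kappa$ be the kind of the edge $t't$. By (G1), the contribution of $t$ is
$$\lesssim\frac{\mathbf 1[\varphi(t')\in N_{H_\kappa}(x)]}{p\rho_\kappa\alpha_\sigma d}. \tag{13}$$
When $t'$ is placed, its proposal gives $N_{H_\kappa}(x)$ probability $\lesssim p\rho_\kappa$. There are three cases.

* If $t'$ is a satellite, this follows from (G2).
* If $t'$ is an ordinary child of a hub, it follows from the first part of (G3).
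* Otherwise it follows from (G1) and the second part of (G3), because $\varphi(t'')$ is undamaged or usable, and its colour is neither $s$ nor that of $x$.

Apply Lemma 4(i) to the indicators of the sets $N(v)\cap N_{H_\kappa}(x)$, divided by $\sqrt d$. It shows that w.o.p. the actual conditional probabilities are also $\lesssim p\rho_\kappa$, for all $x$ at once.

Group the terms (13) by $t'$, and count a group only when this bound on the conditional probability holds. Each group is at most $\delta^{-O(1)}/h$. The conditional means total
$$\lesssim(\alpha_\sigma-\varepsilon)/\alpha_\sigma\le1-\varepsilon .$$
By Freedman's inequality and localisation, w.o.p. the sum is at most $1-\varepsilon+O(\gamma)$ for every $x$.

Thus, with probability $1-O(\eta^{1/4})$, every load stays below $1-\varepsilon/2$. This proves (F1) and Proposition 5. ∎

## 7. Proof of Theorem 2

In a $p$-regular state, perform the run of Proposition 5 with a uniformly random type. Then every surviving resource is used, in expectation,
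$$\lesssim\frac1{\lambda pn} \tag{14}$$
times. For a pair $(z,v)$, this follows from (F2), since only one of the $\lambda K$ types can use it. For an edge of $H_\kappa$, property (F3) and count 4 of Section 5 give the bound $\lesssim(1+\delta)m_\kappa/(p\rho_\kappa nd)$. This implies (14) by the definition of $\rho_\kappa$.

**The process.** Put $\tau=1/(nd^2)$ and $p_i=(1-\tau)^i$. Start with all resources. For each $i\ge0$ with $p_i\ge\varepsilon$, perform the following step.

If the state is $p_i$-regular, then with probability $\tau(1-\varepsilon)\lambda p_in$ perform the run above. *Accept* it if all of $T$ is placed, its projection is injective, and no link projects to an edge of a previously accepted copy. If it is accepted, delete the resources it uses.

By (14), this deletes each surviving resource with probability at most $\tau$. On the event that no run is performed, delete at most one resource. Choose the probabilities so that each surviving resource is deleted in this step with total probability exactly $\tau$. This is possible because there are at most $2nd$ resources.

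The accepted copies are edge-disjoint in $G$:

* Links lie in $R$ and are checked on acceptance.
* Edges of kinds 0, 1 and 2 are resources.
* The image of a star edge determines its hub $z$ through its role, and hence determines the resource $(z,\varphi(z))$.
* Distinct edges with roles have distinct projections.

No two accepted copies agree at a hub. In particular there are at most $n$ of them, and their links have at most $16hn\le Kn$ lifts to $\Gamma$. By (F1) and (F5), each run is accepted with probability at least $1-2\gamma$.

**Claim.** For each $i$ with $p_i\ge\varepsilon$, w.o.p. the state before step $i$ is $p_i$-regular.

*Proof.* By Markov's inequality, it suffices to show that each fixed vertex $u$ is good w.o.p. This involves $d^{O(1)}$ quantities, since in (G3) only vertices $u'$ within distance 2 of $u$ matter. Let $X_i$ be one of these quantities.

It counts the surviving members of a fixed family of $j$-element sets of resources. Here $j=1$, except in the second part of (G3), where the members are pairs $\{uy,u'y\}$ and $j=2$. One step lowers $X_i$ by at most $b$, where

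* $b=4d/h$ in (G1) and (G3), because non-hubs have degree at most $2d/h$;
* $b=1$ in (G2), because $u$ can only be the lower end of an edge of kind $\kappa$;
* $b=1$ in (G4);
* $b=d$ in (G5).

The expected decrease is $j\tau X_i$ minus, when $j=2$, the expected number of pairs that lose both edges at once.

Such a pair is the image of two adjacent tree edges. The earlier of them is mapped to an edge at $u$ or $u'$. The lower end of the later one is ordinary, and is mapped to the other of these two vertices. There are at most $2d$ possible images of the earlier edge, and at most $4d/h$ choices of the later tree edge. By (14) and (F4), the expected number of such pairs in one step is at most
$$\tau\cdot2d\cdot\frac{4d}h\cdot\frac{\delta^{-O(1)}}d=\tau\,\delta^{-O(1)}b .$$

There are $O(\tau^{-1}\log d)$ steps. Hence $X_i/(1-j\tau)^i$ is a martingale plus a total drift of at most $\delta^{-O(1)}b$. The martingale has increments at most $\delta^{-O(1)}b$, and its conditional variances sum to at most $\delta^{-O(1)}bX_0$. By Freedman's inequality, w.o.p.
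$$X_i=p_i^jX_0\pm\delta^{-O(1)}\bigl(\sqrt{bX_0}+b\bigr).$$

Relative to the right sides of (G1) and (G3), this error is at most $\delta^{-O(1)}h^{-1/2}\ll\gamma$. Relative to those of (G2), (G4) and (G5), it is at most $K^{O(1)}d^{-1/2}\ll\zeta$. The initial relative errors were $O(\zeta^2)$, so $u$ is good w.o.p. ∎

Finally, $\sum_{i:p_i\ge\varepsilon}\tau p_i\ge1-\varepsilon$. So the expected number of accepted copies is at least
$$(1-d^{-\omega(1)})(1-2\gamma)(1-\varepsilon)^2\lambda n\ge(1-3\varepsilon)\lambda n .$$
Some outcome attains this number. Every vertex of $Z_0$ is a hub, so Theorem 2 follows, and with it Theorem 1. ∎

## References

1. J. Blikstad, O. Svensson, R. Vintan and D. Wajc, Online edge coloring is (nearly) as easy as offline, arXiv:2402.18339.
2. F. Botler and A. Talon, Decomposing 8-regular graphs into paths of length 4, arXiv:1607.01456.
3. P. Condon, J. Kim, D. Kühn and D. Osthus, A bandwidth theorem for approximate decompositions, *Proc. London Math. Soc.* 118 (2019).
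4. D. A. Freedman, On tail probabilities for martingales, *Ann. Probab.* 3 (1975), 100–118.
5. S. Glock, D. Kühn and D. Osthus, Extremal aspects of graph and hypergraph decomposition problems, arXiv:2008.00926.
6. R. Häggkvist, Decompositions of complete bipartite graphs, in *Surveys in Combinatorics 1989*, LMS Lecture Note Series 141, 115–147.
7. M. S. Jacobson, M. Truszczyński and Zs. Tuza, Decompositions of regular bipartite graphs, *Discrete Math.* 89 (1991), 17–27.
8. K. F. Jao, A. V. Kostochka and D. B. West, Decomposition of Cartesian products of regular graphs into isomorphic trees, *J. Comb.* 4 (2013), 469–490.
9. P. Keevash and K. Staden, Ringel's tree packing conjecture in quasirandom graphs, arXiv:2004.09947.
10. M. Kouider and Z. Lonc, Path decompositions and perfect path double covers, *Australas. J. Combin.* 19 (1999), 261–274.
11. R. Montgomery, A. Müyesser, A. Pokrovskiy and B. Sudakov, Approximate path decompositions of regular graphs, arXiv:2406.02514.
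12. R. Montgomery, A. Pokrovskiy and B. Sudakov, Embedding rainbow trees with applications to graph labelling and decomposition, *J. Eur. Math. Soc.* 22 (2020).
13. R. Montgomery, A. Pokrovskiy and B. Sudakov, A proof of Ringel's conjecture, *Geom. Funct. Anal.* 31 (2021); arXiv:2001.02665.
14. V. Rödl, On a packing and covering problem, *European J. Combin.* 6 (1985), 69–78.
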